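# Ageing of the Hopfield Model at Small Load: Exact Correlations after a Quench

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath dynamics of the Hopfield model, with Ising spins and binary patterns, after a quench from infinite temperature. The number of neurons tends to infinity first and the load $\alpha$ is small. For $T=1+x\sqrt\alpha$ below $T_g=1+\sqrt\alpha$, we obtain the two-time auto-correlation in closed form, with an error bound, up to times of order $1/(\alpha\ln\alpha^{-1})$. Its ageing part is $(T_g-T)[2\sqrt{tt_w}/(t+t_w)]^{3/2}$, and the magnetization decays as $t^{-3/4}$. For every fixed $0<T<1$, inside the retrieval phase, we prove that the motion on the time scale $\alpha^{-1/2}$ obeys the zero-temperature equations of a spherical mixed spin glass with an explicit covariance. No Ansatz on the long-time behaviour is used.

A spin glass quenched below its freezing temperature ages: the older it is, the more slowly it relaxes, although it eventually forgets any given configuration. This scenario is known as weak ergodicity breaking [1]. It can be worked out exactly for the spherical model with pair interactions [2,3]. For spherical models with multi-spin interactions, the correlation and response obey closed equations [4], which have been derived rigorously [5].

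Ising spins are harder, because their mean-field description is a whole single-spin process with memory [6]. Ageing theorems exist for simplified hopping dynamics [7], and the finite-size quench of the Sherrington–Kirkpatrick (SK) model has been described at its critical point [8].

For the Hopfield model [9], the replica phase diagram is classical [10] and the limiting free energy has recently been determined [11]. Its dynamical mean-field equations [12], its relaxation with finitely many patterns [13] and a spherical variant [14] have also been studied. Evidence for ageing comes from the simulations of Montemurro, Tamarit, Stariolo and Cannas [15]. For $\alpha\ge0.2$ they found SK-like behaviour, with a failure of $t/t_w$ scaling, and at $\alpha=1$ a magnetization exponent that varies with temperature. They left the retrieval phase for further study. We know of no published proof of ageing for this model, nor of a calculation of its ageing function.

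This paper has two aims, both at small load. The first is to prove ageing in the spin-glass phase and compute its scaling function. The second is to determine the slow dynamics in the retrieval phase. The mechanism is that the vector of overlaps with the patterns settles near a sphere of almost degenerate states, where it feels a random force of relative size $\sqrt\alpha$. A static analogue, with two Gaussian patterns, appears in [16].

We first define the model. We then state and prove the results, and close with a discussion of their scope.

## I. Model

The patterns $\xi_i^\mu$ ($i\le N$, $\mu\le p$) are independent uniform signs, and $p/N\to\alpha$. The couplings are $J_{ij}=N^{-1}\sum_\mu\xi_i^\mu\xi_j^\mu$ for $i\ne j$. Let $\Xi$ be the $N\times p$ pattern matrix, with rows $\xi_i$. The overlaps and local fields are

$$m=\Xi^{\mathsf T}S/N\in\mathbb R^p,\qquad h_i=\xi_i\cdot m-(p/N)S_i .$$

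Each spin has a Poisson clock of rate one. When it rings, the spin is set to $\pm1$ with probability $(1\pm\tanh\beta h_i)/2$, where $\beta=1/T$. The initial state is uniform and independent of the patterns. We study

$$C(t,t_w)=N^{-1}S(t)\cdot S(t_w),\qquad t\ge t_w .$$

By the gauge change $\xi_i\to S_i(0)\xi_i$, the quantity $C(t,0)$ has the law of the magnetization after a fully magnetized start.

In the replica phase diagram [10], the spin-glass phase lies below $T_g=1+\sqrt\alpha$. At small load, retrieval states appear below $T_M\approx1-1.95\sqrt\alpha$. We write

$$\varepsilon=\sqrt\alpha,\qquad L=\ln(e/\alpha),$$

and $g$ denotes a standard Gaussian variable.

Bounds written with $O(\cdot)$ or $\lesssim$ hold for all sufficiently small $\alpha$, with probability tending to one as $N\to\infty$. Their constants never depend on $\alpha$ or $N$. The symbol $o_N(1)$ means convergence to zero in probability as $N\to\infty$. The symbol $o(1)$ means convergence in probability as $N\to\infty$ and then $\alpha\to0$.

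## II. Results

### A. Ageing

We begin near $T=1$. Let $\rho(d\lambda)=\sqrt{4-\lambda^2}\,d\lambda/2\pi$ be the semicircle law, and let

$$\phi(s)=\int e^{(\lambda-2)s}\rho(d\lambda)=\frac{e^{-2s}I_1(2s)}{s}\sim\frac{s^{-3/2}}{2\sqrt\pi}\quad(s\to\infty).$$

For real $x$ define

$$\pi_x(d\lambda)=\frac{\rho(d\lambda)}{1-x\lambda+x^2}+\mathbf 1_{|x|>1}(1-x^{-2})\,\delta_{x+1/x},\qquad \Gamma(s)=\int e^{2(\lambda-2)s}\pi_x(d\lambda),$$

$$Q(s,s')=\frac{2}{\sqrt{\Gamma(s)\Gamma(s')}}\int_0^{s'}\phi(s+s'-2u)\Gamma(u)\,du,\qquad s\ge s'.$$

This is the correlation of a soft spherical model of the kind solved in [2,3].

**Theorem 1.** *Let $T=1+x\varepsilon$ with $x<1$ fixed. There is $c=c(x)>0$ such that, for $0\le t_w\le t\le c/(\alpha L)$,*

$$C(t,t_w)=e^{-(t-t_w)}+(1-e^{-(t-t_w)})\,\varepsilon Q(\varepsilon t,\varepsilon t_w)+O\big(\alpha^{3/4}L^{3/2}+\alpha^{3/2}Lt\big).\tag{1}$$

*In particular, if $\alpha^{-1/2}\ll t_w<t\ll1/(\alpha L)$ and $t-t_w\ge L$, then*

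$$C(t,t_w)=\varepsilon\int_{\varepsilon(t-t_w)}^\infty\phi(u)\,du+(T_g-T)\Big(\frac{2\sqrt{tt_w}}{t+t_w}\Big)^{3/2}+\varepsilon\,o(1).\tag{2}$$

*For each fixed $s'>0$, $Q(s,s')$ decays as $s^{-3/4}$.*

*For $x\ge1$, Eq. (1) holds on every bounded range of $\varepsilon t$, and*

$$\lim_{s\to\infty}Q(s+\tau,s)=\int_\tau^\infty\phi(u)\,e^{-(x+1/x-2)u}du .$$

Equation (2) is weak ergodicity breaking with exact $t/t_w$ scaling. A stationary decay leads to the plateau $T_g-T$, and a decay to zero follows on the scale of the age. The plateau disappears exactly at $T_g$, and nothing changes on crossing $T_M$.

Now fix $0<T<1$. The function

$$\kappa(r)=\beta\,\mathbb E\operatorname{sech}^2(\beta rg)-1$$

is strictly decreasing and has a unique positive zero $r_*$. Gaussian integration by parts gives $r_*=\mathbb E\,g\tanh(\beta r_*g)<1$. Set

$$\theta(z)=\tanh(\beta r_*z)/r_*,\qquad f(c)=\mathbb E\,\theta(g)\theta(g'),$$

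where $g,g'$ are standard Gaussians of correlation $c$. Then $f'(c)=\mathbb E\,\theta'(g)\theta'(g')$, $f'(0)=1$ and $r_*^2f(1)=1-T$. The Taylor series of $f$ is odd and has nonnegative coefficients, infinitely many of them nonzero.

For $s\ge s'$ consider

$$\begin{aligned}
\partial_sR(s,s')&=-\nu(s)R(s,s')+\int_{s'}^sR(s,u)f'(K(s,u))R(u,s')\,du,\\
\partial_sK(s,s')&=-\nu(s)K(s,s')+\int_0^sR(s,u)f'(K(s,u))K(u,s')\,du+\int_0^{s'}f(K(s,u))R(s',u)\,du,\\
\nu(s)&=\int_0^sR(s,u)\big[f(K)+Kf'(K)\big](s,u)\,du,
\end{aligned}\tag{3}$$

with $K$ symmetric and $K(s,s)=R(s,s)=1$. These are the equations of [4] for gradient descent in a spherical spin glass whose covariance has derivative $f$. That model is a mixture of $2$-, $4$-, $6$-, … spin interactions.

**Theorem 2.** *Fix $0<T<1$ and $s_{\max}$. System (3) has a unique continuous solution with $|K|\le1$. For $2\varepsilon^{-1/2}\le t_w\le t\le s_{\max}/\varepsilon$,*

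$$C(t,t_w)=e^{-(t-t_w)}+(1-e^{-(t-t_w)})\,r_*^2f\big(K(\varepsilon t,\varepsilon t_w)\big)+o(1).\tag{4}$$

*Moreover:*

*(a) $K(\tau,0)<1$ for small $\tau>0$, whereas $K(s+\tau,s)\to1$ as $s\to\infty$ for every $\tau$. Thus the decay below the plateau $1-T$ depends on the age.*

*(b) For $\frac12\le T<1$ and all $s\ge s'$, with an absolute constant,*

$$\frac{r_*^2f(K(s,s'))}{1-T}=\frac{\phi(s+s')}{\sqrt{\phi(2s)\phi(2s')}}+O\big(\sqrt{1-T}\,(1+s)\big).$$

Part (b) gives the scaling function of (2) again, for $1\ll s'\le s\ll(1-T)^{-1/2}$.

### B. Decay of the Magnetization

**Theorem 3.** *Write $s=\varepsilon t$. In the setting of Theorem 1, for $t\ge3L$,*

$$C(t,0)=\alpha\Big[\frac{\phi(s)}{\sqrt{\Gamma(s)}}+O\big(\alpha^{1/4}L(1+s)\big)\Big].\tag{5}$$

*For fixed $0<T<1$ and $s>0$,*

$$C(t,0)=\varepsilon\big[r_*\sqrt{1-T}\,K(s,0)+o(1)\big].\tag{6}$$

For $x<1$ and $1\ll s\le\alpha^{-1/8}$, Eq. (5) gives

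$$C(t,0)\sim(2/\pi)^{1/4}(1-x)\,\alpha\,s^{-3/4}.$$

The exponent is independent of the temperature in this range.

### C. Dynamics of the Overlaps

This subsection derives the equation for $m$ on which the proofs rest. Constants may depend on an upper bound for $\beta$.

The spins obey $dS_i=(\tanh\beta h_i-S_i)\,dt+dM_i$. The $M_i$ are martingales without common jumps, and $d\langle M_i\rangle=2(1-S_i\tanh\beta h_i)\,dt$. Hence, for any vector $a\in[-1,1]^N$ known at time $t'$,

$$\frac{a\cdot S(t)}N=e^{-(t-t')}\frac{a\cdot S(t')}N+\int_{t'}^te^{-(t-u)}\frac{a\cdot\tanh\beta h(u)}N\,du+o_N(1).\tag{7}$$

Put $W=\Xi^{\mathsf T}\Xi/N$ and $A=(W-I)/\varepsilon-2-\varepsilon$. By the Marchenko–Pastur and Bai–Yin theorems [17], the extreme eigenvalues of $W$ converge to $(1\pm\varepsilon)^2$. The limiting spectral law of $A+2$ is $\rho(d\lambda)/(1+\varepsilon\lambda+\varepsilon^2)$. Therefore $\|W-I\|\le3\varepsilon$ and $|m|\le2$. On any range of $s$ that does not grow with $N$,

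$$\|e^{sA}\|\le2,\qquad p^{-1}\operatorname{tr}e^{sA}=\phi(s)(1+O(\varepsilon)).\tag{8}$$

Suppose $v$ has i.i.d. bounded centred coordinates and is independent of $\Xi$. Then

$$(\Xi^{\mathsf T}v/N)\cdot e^{sA}(\Xi^{\mathsf T}v/N)=\alpha\,\mathbb Ev_1^2\;\phi(s)(1+O(\varepsilon)).\tag{9}$$

Indeed, given $\Xi$, this form has mean $\mathbb Ev_1^2\operatorname{tr}(We^{sA})/N$ and variance $O(1/N)$.

We first show that no pattern is retrieved.

**Lemma 1.** *For fixed $\alpha$, $T$ and $t_1$, $\ \sup_{t\le t_1}\|m(t)\|_\infty=o_N(1)$.*

*Proof.* Fix $\mu$, and let $P'$ be the law of the dynamics with pattern $\mu$ deleted from the couplings. The deletion changes each field by at most $|m_\mu|+1/N$. The flip rates $w_i'$ under $P'$ are at most one, and their logarithms are $2\beta$-Lipschitz in the field.

Let $\varrho_i$ be the ratio of the true rate to $w_i'$, and $\mathcal D_t$ the likelihood ratio of the trajectories. Then $\mathcal D_t^2\exp\big(-\int_0^t\sum_iw_i'(\varrho_i-1)^2\big)$ is a $P'$-martingale, and

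$$\sum_iw_i'(\varrho_i-1)^2\le BN(m_\mu^2+N^{-2}),\qquad B=B(\beta).$$

Fix $a>0$, put $b=4e^2B$, and let $\vartheta$ be the first time at which $|m_\mu(t)|\ge ae^{bt}$. For large $N$,

$$\mathbb E'\,\mathcal D^2_{\vartheta\wedge(k+1)/b}\le\exp(Na^2e^{2k}/4).$$

Under $P'$ the trajectory is independent of $\xi^\mu$, and by time $t$ it visits on average at most $1+Nt$ configurations. Hoeffding's inequality gives

$$P'\big(k\le b\vartheta<k+1\big)\le2\big(1+N(k+1)/b\big)\exp(-Na^2e^{2k}/2).$$

By Cauchy–Schwarz, the true probability of this event is $O(\sqrt N\,e^{-Na^2/8})$. Sum over $k\le bt_1$ and over $\mu$, and then let $a\to0$. ∎

Next define

$$F_N(m)=\frac1N\sum_i\xi_i\tanh(\beta\xi_i\cdot m),\qquad F=\mathbb EF_N,\qquad G=F_N-F .$$

The following estimates are uniform over overlap space, in the spirit of [18].

**Lemma 2.** *There is an absolute constant $B_0$ for which the following hold with probability tending to one.*

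*(a) For every unit vector $u$, any $p$ indices contribute at most $B_0pL$ to $\sum_i(\xi_i\cdot u)^2$. In particular, at most $p$ indices have $(\xi_i\cdot u)^2>B_0L$.*

*(b) For given $0<r\le2$,*

$$\sup_{|m|\le r}\|\nabla G(m)-\beta(W-I)\|\lesssim\varepsilon r\min(1,r\sqrt L)+\alpha L.$$

*Proof.* (a) A $p\times p$ sign matrix has squared norm $O(p+t)$ with probability at least $1-2e^{-t}$ [19]. Take $t=2pL$ and sum over the at most $(eN/p)^p$ choices of rows. We may assume $B_0\ge4$.

(b) The matrix in question is $-\beta$ times the centred empirical average of $\tanh^2(\beta\xi_i\cdot m)\,\xi_i\xi_i^{\mathsf T}$. It suffices to bound its quadratic form on a $\frac14$-net of at most $9^p$ unit vectors $u$. Make the replacements

$$(\xi_i\cdot u)^2\to a_i=\min\{(\xi_i\cdot u)^2,B_0L\},\qquad \tanh^2\beta z\to\chi(z)=\tanh^2\big(\beta\min\{|z|,r\sqrt{B_0L}\}\big).$$

They affect at most $2p$ indices, so by (a) they change the empirical average by $O(\alpha L)$. By Hoeffding's inequality they change its expectation by $O(\alpha)$.

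The function $\chi$ vanishes at zero and has Lipschitz constant $\ell\lesssim\min(1,r\sqrt L)$. Symmetrization and contraction [19] bound the expected supremum over $m$ of the centred average by

$$4\ell r\,\mathbb E\Big|\frac1N\sum_i\pm a_i\xi_i\Big|\lesssim\ell r\varepsilon,$$

where the signs are independent and we used $|\xi_i|^2=p$.

The summands are $O(L)$ and have variance $O(r^4)$. By Bousquet's inequality [19], outside an event of probability $e^{-3p}$ the supremum is at most twice its mean plus $O(r^2\varepsilon+\alpha L)$. A union bound over the net finishes the proof. ∎

In particular, $G(0)=0$ and $G$ is $O(\varepsilon)$-Lipschitz on the ball $|m|\le2$.

To evaluate $F$, put $X=\xi_1\cdot m-\xi_1^\mu m_\mu$ and average over $\xi_1^\mu$. This gives $F_\mu(m)=\beta m_\mu\mathbb E\operatorname{sech}^2\beta X+O(|m_\mu|^3)$. Lindeberg's replacement of $X$ by $|m|g$ costs $O(\|m\|_\infty)$ in this expectation. Hence

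$$|F(m)-m-\kappa(|m|)m|\lesssim\|m\|_\infty.\tag{10}$$

The absence of self-couplings contributes

$$\tanh\beta h_i=\tanh(\beta\xi_i\cdot m)-\beta\alpha S_i+O\big(\alpha|\xi_i\cdot m|+\alpha^2\big).\tag{11}$$

Combining (10), (11) and Lemma 1, and writing $Z=\Xi^{\mathsf T}M/N$, we obtain

$$dm=\big[\kappa(|m|)m+G(m)+e\big]dt+dZ,\qquad|e|\lesssim\alpha(|m|+\alpha).\tag{12}$$

This holds on any time interval that does not grow with $N$.

### D. Proof of Theorem 1 and Eq. (5)

**1. The function $\Gamma$.** Let $\sigma$ be the Stieltjes transform of $\rho$ at $2+z/2$, so that $\sigma+1/\sigma=2+z/2$. The Stieltjes transform of $\pi_x$ is $\sigma/(1-x\sigma)$, as one checks from the jump across the cut and the residue at $\sigma=1/x$. Thus $\Gamma$ has Laplace transform $\sigma/[2(1-x\sigma)]$. It follows that

$$\Gamma'=2(x-2)\Gamma+4\,\phi_2*\Gamma,\qquad\Gamma(0)=1,\qquad\phi_2(s)=\phi(2s),\tag{13}$$

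where $*$ denotes convolution on $[0,s]$. For $x<1$,

$$\Gamma(s)\sim\frac{\phi(2s)}{(1-x)^2},\qquad\int_0^\infty\Gamma=\frac1{2(1-x)}.\tag{14}$$

On the ranges considered in Theorem 1 we therefore have $\Gamma\asymp\phi\asymp(1+s)^{-3/2}$. Consequently

$$\phi_2*\Gamma\lesssim\Gamma,\qquad\Gamma*\Gamma\lesssim\Gamma,\qquad\int_0^s\sqrt\Gamma\lesssim(1+s)\sqrt{\Gamma(s)}.\tag{15}$$

The function $Q$ is bounded, by (15) and $\phi(a+b)^2\le\phi(2a)\phi(2b)$. It is Lipschitz in its first argument, since $\Gamma'/\Gamma$ and $\phi'/\phi$ are bounded.

**2. Linearization.** Define

$$y(s)=\varepsilon^{-1/2}m(s/\varepsilon),\qquad Y(s)=\varepsilon^{-1/2}Z(s/\varepsilon),\qquad\gamma(s)=\exp\Big(2\int_0^s(x-2+|y|^2)\Big).$$

Choose $B$ with $B^2>2+\sup_sQ(s,s)$. Stop the process when $|y|>B$ or when $\gamma/\Gamma\notin[\frac12,2]$.

Until then, Lemma 2(b) with $r=B\sqrt\varepsilon$ gives $G(m)=\beta(W-I)m+O(\alpha L|m|)$. Also $\kappa(|m|)=-\varepsilon(x+|y|^2)+O(\alpha)$. Equation (12) becomes

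$$dy=\big[(A+2-x-|y|^2)y+\tilde e\big]ds+dY,\qquad|\tilde e|\lesssim\varepsilon L.$$

Hence $w=\sqrt\gamma\,y$ satisfies $w(s)=e^{sA}y(0)+w_1(s)+w_2(s)$, where

$$w_1(s)=\int_0^se^{(s-u)A}\sqrt\gamma\,dY,\qquad w_2(s)=\int_0^se^{(s-u)A}\sqrt\gamma\,\tilde e\,du .$$

By (8), (9) and (15),

$$|e^{sA}y(0)|\lesssim\sqrt{\varepsilon\Gamma(s)},\qquad|w_2(s)|\lesssim\varepsilon L(1+s)\sqrt{\Gamma(s)}.\tag{16}$$

**3. The noise.** The matrix bracket of $Y$ is

$$d\langle Y\rangle=\frac2{\alpha N}\big(W-\Xi^{\mathsf T}D\,\Xi/N\big)ds,\qquad D=\operatorname{diag}(S_i\tanh\beta h_i).$$

By Lemma 2(a), all but $p$ entries of $D$ are $O(\sqrt{\varepsilon L})$, and the others contribute $O(\alpha L)$ to the norm of $\Xi^{\mathsf T}D\,\Xi/N$. So the matrix in parentheses is $I+O(\sqrt{\varepsilon L})$.

Apply Itô's product formula to the two stochastic integrals defining $w_1(s)$ and $w_1(s')$, as processes in their upper limit. The martingale remainder has variance $O(1/N)$ at fixed $\alpha$. Indeed, $\|d\langle Y\rangle/ds\|$ and the squared jumps are $O(1/N)$, and jumps occur at rate $O(N)$. Since $e^{uA}$ is positive, (8) gives

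$$w_1(s)\cdot w_1(s')=2\big(1+O(\sqrt{\varepsilon L})\big)\int_0^{s'}\phi(s+s'-2u)\gamma(u)\,du+o_N(1).\tag{17}$$

The error is uniform in the times. To see this, put $\tilde Y=\int\sqrt\gamma\,dY$. The same calculation and Doob's inequality give $|\tilde Y(s)-\tilde Y(s')|^2\le O(|s-s'|)+o_N(1)$ uniformly. The identity $w_1(s)=\tilde Y(s)+\int_0^sAe^{(s-u)A}\tilde Y(u)\,du$ then lets us pass from a finite grid to all times.

**4. Closing the estimate.** Let $\eta(s)=\sqrt{\varepsilon L}+\varepsilon Ls$, which is small on the stated range. Equations (15)–(17) give

$$\gamma'=2(x-2)\gamma+2|w|^2=2(x-2)\gamma+4\,\phi_2*\gamma+O(\eta\Gamma).$$

By (13), $\Gamma$ is the fundamental solution of this linear equation. As $\eta$ is increasing,

$$|\gamma-\Gamma|\lesssim\Gamma*(\eta\Gamma)\lesssim\eta\Gamma .$$

Inserting this in (16) and (17) yields

$$y(s)\cdot y(s')=Q(s,s')+O(\eta(s)).\tag{18}$$

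If $c$ and $\alpha$ are small enough, neither stopping condition can be reached, since the jumps of $y$ are $o_N(1)$. Thus (18) holds on the whole range.

**5. The spins.** We have $|z-\tanh z|\le\min(|z|,|z|^3)$. By Lemma 2(a) and (11), the vector $\tanh\beta h-\beta\Xi m$ has root mean square $O((\varepsilon L)^{3/2})$. Hence

$$N^{-1}S(t_w)\cdot\tanh\beta h(u)=\beta\,m(t_w)\cdot m(u)+O((\varepsilon L)^{3/2}).$$

Equation (1) now follows from (7) with $a=S(t_w)$, from (18), and from the Lipschitz property of $Q$.

The magnetization needs more precision. Regard $S(0)$ as one more pattern, and apply Lemma 2(b) to the enlarged matrix at the points $(0,m)$. The extra component of $G$ is

$$G_0(m)=N^{-1}S(0)\cdot\tanh(\beta\Xi m)=\beta\,m(0)\cdot m+O(\alpha L|m|).$$

By (9) and (16),

$$y(0)\cdot w(s)=\varepsilon\phi(s)(1+O(\varepsilon))+O\big(\varepsilon^{3/2}L(1+s)\sqrt{\Gamma(s)}\big),$$

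because $y(0)\cdot w_1(s)$ has variance $O(1/N)$. Thus $G_0(m(u))$ equals the right side of (5) at $s=\varepsilon u$.

The correction (11) adds $-\beta\alpha C(u,0)+O(\alpha^{5/4})$, and $|C(u,0)|\le e^{-u}+O(\varepsilon)$ by (1). Equation (7) with $a=S(0)$ gives (5).

**6. Long times.** Let $x<1$, and split the integral defining $Q$ at $u=s'/2$. Put $\tau=s-s'$ and let $s'\to\infty$.

By (14) and dominated convergence, the first part is asymptotic, uniformly in $\tau\ge0$, to

$$(1-x)\frac{\phi(s+s')}{\sqrt{\phi(2s)\phi(2s')}}\sim(1-x)\Big(\frac{2\sqrt{ss'}}{s+s'}\Big)^{3/2}.$$

The second part converges to $\int_\tau^\infty\phi$, uniformly for bounded $\tau$. It is also bounded by a constant times

$$(s/s')^{3/4}\min\{(1+\tau)^{-1/2},\,s'\tau^{-3/2}\}\lesssim(1+\tau)^{-1/2},$$

so the convergence is uniform in all $\tau$. Since $\varepsilon(1-x)=T_g-T$, this proves (2). For fixed $s'$, $Q(s,s')$ is asymptotic to a constant times $\phi(s)/\sqrt{\Gamma(s)}$, which gives the $s^{-3/4}$ law.

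Finally, $\Gamma(s)$ is asymptotic to a constant times $s^{-1/2}$ for $x=1$, and times $e^{2(x+1/x-2)s}$ for $x>1$. In both cases the first part vanishes, and the second gives the stated stationary limit. ∎

### E. Proof of Theorem 2 and Eq. (6)

**1. The initial growth.** Put $\kappa_0=\beta-1$ and $t_0=\varepsilon^{-1/2}$. Let $S^0$ be the $\beta=0$ dynamics, started from $S(0)$ and driven by the same clocks and uniform variables. Let $M^0$ be its martingales, and define

$$v(t)=S(0)+\int_0^te^{-\kappa_0u}dM^0(u)=e^{-\kappa_0t}S^0(t)+\beta\int_0^te^{-\kappa_0u}S^0(u)\,du .$$

Its coordinates are i.i.d., centred, uniformly bounded and independent of $\Xi$. They satisfy

$$\mathbb Ev_1(t)S_1(0)=1,\qquad\mathbb Ev_1(t)^2=1+(1-e^{-2\kappa_0t})/\kappa_0\ \uparrow\ (1-T)^{-1}.$$

Write $m=\Lambda w$, with $\Lambda(t)=\exp\int_0^t\kappa(|m|)$. By (12),

$$w(t)=m(0)+\int_0^t\Lambda^{-1}dZ+\int_0^t\Lambda^{-1}(G+e)\,du .$$

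Stop when $|w|>B\varepsilon$, where now $B=2(1-T)^{-1/2}$. Until then, the monotonicity of $\kappa$ gives

$$|m(u)|\le B\varepsilon e^{\kappa_0u},\qquad\Lambda(u)\ge\min\{e^{\kappa(r_*/2)u},\,r_*/(2B\varepsilon)\}.\tag{19}$$

In particular, $\Lambda(u)\to e^{\kappa_0u}$ for each fixed $u$ as $\varepsilon\to0$. The last integral in $w$ is $O(\varepsilon^2t_0)$ for $t\le t_0$.

A disagreement between $S_i$ and $S_i^0$ is created at rate at most $|\tanh\beta h_i|$. Moreover,

$$d\langle M_i-M_i^0\rangle/du\lesssim|\tanh\beta h_i|+|S_i-S_i^0| .$$

By (19), the expected site average of the right side, before stopping, is $O(\varepsilon e^{\kappa_0u})$. Since $|\xi_i|^2=p$, Doob's inequality bounds the mean squared supremum of

$$\int\Lambda^{-1}dZ-N^{-1}\Xi^{\mathsf T}\!\int e^{-\kappa_0u}dM^0$$

by a constant times

$$\alpha\,\mathbb E\int_0^{t_0}\Big[(\Lambda^{-1}-e^{-\kappa_0u})^2+\varepsilon e^{-\kappa_0u}\Big]du ,$$

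with the integral stopped. By (19) and dominated convergence this is $o(\alpha)$. Therefore $w(t)=\Xi^{\mathsf T}v(t)/N+\varepsilon\,o(1)$, uniformly up to $t_0$ or the stopping time.

The law of large numbers and Doob's inequality give $|\Xi^{\mathsf T}v(t)/N|^2=\alpha\,\mathbb Ev_1(t)^2+o_N(1)$ uniformly. So the stopping time is reached before $t_0$ with vanishing probability.

On $[t_0/2,t_0]$ the quantity $r=\Lambda\varepsilon(1-T)^{-1/2}$ equals $|m|(1+o(1))$. It solves $r'=r\,\kappa(r(1+o(1)))$, and by (19) it starts away from zero. Hence $r(t_0)\to r_*$. With $v=v(t_0)/(\mathbb Ev_1(t_0)^2)^{1/2}$, we conclude that

$$m(t_0)=r_*n^0+o(1),\qquad n^0=\Xi^{\mathsf T}v/|\Xi^{\mathsf T}v| .$$

**2. Motion on the sphere.** Apply Itô's formula to $|m|$ and $n=m/|m|$ on $[t_0,s_{\max}/\varepsilon]$, as long as $|m|\ge r_*/2$. The martingale terms have mean square $O(\alpha t)=O(\varepsilon)$. The second-order terms are bounded by a constant times the sum of the squared jumps, which is also $O(\varepsilon)$.

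The radial drift is $|m|\kappa(|m|)+O(\varepsilon)$, which is restoring towards $r_*$. Thus $|m|=r_*+o(1)$ throughout. Let $P_n$ be the projection orthogonal to $n$. Then

$$n(t)=n^0+\varepsilon\int_{t_0}^tV(n(u))\,du+o(1),\qquad V(n)=\frac{P_nG(r_*n)}{\varepsilon r_*}.$$

By Lemma 2, $V$ is bounded and Lipschitz on the sphere, uniformly in $\alpha$. Let $\bar n(s)$ solve $\bar n'=V(\bar n)$ with $\bar n(0)=n^0$. Gronwall's inequality gives

$$\sup_{t_0\le t\le s_{\max}/\varepsilon}|m(t)-r_*\bar n(\varepsilon t)|=o(1).\tag{20}$$

**3. Discretization.** We follow the strategy of [20]. For a fixed step $\delta$, let $n^{k+1}$ be the normalization of

$$n^k+\delta\,P_{n^k}F_N(r_*n^k)/(\varepsilon r_*).$$

Put $X=\Xi/\sqrt p$, $y^k=\sqrt p\,n^k$, $z^k=Xy^k$ and $U^k=\varepsilon X^{\mathsf T}\theta(z^k)$. Up to scalar factors $1+o_N(1)$, we have $y^0=\varepsilon X^{\mathsf T}v$, and $y^{k+1}$ is the normalization of $y^k+\delta P_{n^k}U^k$.

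We use the state evolution theorem for first-order methods with independent sub-Gaussian entries ([21], Sec. 3; see also [20]). In our normalization it reads as follows.

> Let $X$ have independent entries $\pm p^{-1/2}$. Let $(v_i,S_i(0))$ be i.i.d., bounded and independent of $X$, and let $\theta$ be smooth with bounded derivatives. Suppose each $y^{k+1}$ is a fixed linear combination of $y^k$ and $U^k$. For any fixed number of steps, the empirical laws of the coordinates of $(y^k,U^k)_k$ and of $(v,S(0),(z^k)_k)$ converge in probability, with their second moments, to the laws of scalar variables satisfying $y^0=\omega^*$ and
>
> $$U^k=\omega^k+\frac1\varepsilon\sum_{j\le k}\mathbb E\Big[\frac{\partial\theta(z^k)}{\partial\zeta^j}\Big]y^j,\qquad z^k=\zeta^k+\varepsilon\frac{\partial y^k}{\partial\omega^*}v+\varepsilon\sum_{j<k}\frac{\partial y^k}{\partial\omega^j}\theta(z^j).\tag{21}$$
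>
> Here $(\omega^*,\omega^0,\dots)$ is centred Gaussian with the second moments of $(v,\theta(z^0),\dots)$. The vector $\zeta$ is centred Gaussian, independent of $(v,S(0))$, with $\mathbb E\zeta^k\zeta^j=\mathbb Ey^ky^j$.

Our coefficients are empirical scalar products rather than fixed numbers. By induction they converge, and replacing them by their limits changes each $n^k$ by $o_N(1)$. So the theorem applies.

Convergence with second moments implies $\|n^k\|_\infty=o_N(1)$. By (10), the iteration is then an Euler scheme for $V$, up to errors $o_N(1)$. Hence

$$|n^k-\bar n(k\delta)|\lesssim\delta\qquad(k\delta\le s_{\max}).\tag{22}$$

**4. The limit $\alpha\to0$.** The $y^k$ are linear in the $\omega$'s. Write $K_{kj}=\mathbb Ey^ky^j$ and $\delta R_{kj}=\partial y^k/\partial\omega^j$.

The term $j=k$ in $U^k$, which is of order $1/\varepsilon$, is parallel to $y^k$ and is removed by the projection. By induction on $k$, all the other coefficients stay bounded and converge as $\varepsilon\to0$. Indeed, (21) gives $z^k=\zeta^k+O(\varepsilon)$ and, for $j<k$,

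$$\varepsilon^{-1}\,\mathbb E\frac{\partial\theta(z^k)}{\partial\zeta^j}=\delta R_{kj}\,\mathbb E\,\theta'(\zeta^k)\theta'(\zeta^j)+O(\varepsilon).$$

In the limit, $\omega^*$ is independent of the $\omega^k$, and $\mathbb E\omega^k\omega^j=f(K_{kj})$. The recursion becomes

$$y^{k+1}=b_k\Big[(1-\delta\nu_k)y^k+\delta\omega^k+\delta^2\sum_{l<k}R_{kl}f'(K_{kl})y^l\Big].$$

Here $b_k\le1$ is the normalization and $\nu_k$ comes from the projection. Differentiating and taking scalar products, we obtain $R_{k+1,k}=b_k$ and

$$\begin{aligned}
R_{k+1,j}&=b_k\Big[(1-\delta\nu_k)R_{kj}+\delta^2\sum_{j<l<k}R_{kl}f'(K_{kl})R_{lj}\Big]\qquad(j<k),\\
K_{k+1,j}&=b_k\Big[(1-\delta\nu_k)K_{kj}+\delta^2\sum_{l<k}R_{kl}f'(K_{kl})K_{lj}+\delta^2\sum_{l<j}f(K_{kl})R_{jl}\Big]\qquad(j\le k),\\
\nu_k&=\delta\sum_{l<k}R_{kl}\big[f(K_{kl})+K_{kl}f'(K_{kl})\big].
\end{aligned}\tag{23}$$

**5. The limit $\delta\to0$.** Suppose that $K,R\ge0$ up to row $k$. Then the $\nu_l$ with $l\le k$ are nonnegative, so $R_{kj}\le a_{k-j}$, where

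$$a_1=1,\qquad a_{n+1}=a_n+\delta^2f'(1)\sum_{l=1}^{n-1}a_la_{n-l}.$$

As in the response bound of [5], the solution involves the Catalan numbers $\mathrm{Cat}_i\le4^i$:

$$a_n=\sum_i\binom{n-1}{2i}\mathrm{Cat}_i\,(\delta^2f'(1))^i\le e^{2\sqrt{f'(1)}\,n\delta}.$$

Thus $\nu_k$ is bounded in terms of $T$ and $s_{\max}$. For small $\delta$ we have $\delta\nu_k\le1$, so row $k+1$ is nonnegative too. By induction, $R$ and $\nu$ are bounded and $b_k=1+O(\delta^2)$.

It follows that $|y^{k+1}-y^k|=O(\delta)$ in mean square, so $K$ has increments $O(\delta)$ in both indices. The same holds for $R$: in the first index directly from (23), and in the second by Gronwall's inequality applied to $R_{kj}-R_{k,j+1}$.

By Arzelà–Ascoli, the arrays have subsequential limits as $\delta\to0$, and these solve (3). The right sides of (3) are Lipschitz in the supremum norm on bounded sets, and involve only times up to $s$. Gronwall's inequality therefore gives uniqueness, and with it convergence. From (22),

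$$\bar n(s)\cdot\bar n(s')=K(s,s')+o(1).\tag{24}$$

**6. The spins.** The vectors $\psi^k=\tanh(\beta r_*z^k)$ are known at time $t_0$. By (20) and (22), $\tanh\beta h(u)-\psi^k$ has root mean square $O(\delta)+o(1)$ whenever $u\ge t_0$ and $|\varepsilon u-k\delta|\le2\delta$.

Let $k=\lfloor\varepsilon t/\delta\rfloor$ and $j=\lfloor\varepsilon t_w/\delta\rfloor$. Apply (7) with $a=S(t_w)$ between $t_w$ and $t$, and then with $a=\psi^k$ between $t_0$ and $t_w$. This gives

$$C(t,t_w)=e^{-(t-t_w)}+(1-e^{-(t-t_w)})\,\psi^k\cdot\psi^j/N+O(\delta)+o(1).$$

By (21), $\psi^k\cdot\psi^j/N=r_*^2f(K_{kj})+o(1)$. Letting $\delta\to0$ proves (4).

For the magnetization, recall that $G_0$ is $O(\varepsilon)$-Lipschitz and vanishes at zero, by Lemma 2 for the enlarged matrix. Equations (7), (11), (20) and (22) give

$$C(t,0)=G_0(r_*n^k)+\varepsilon\big(O(\delta)+o(1)\big).$$

Now expand (21) to first order in $\varepsilon$. Since $S(0)$ is centred and independent of $\zeta$,

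$$G_0(r_*n^k)\ \longrightarrow\ r_*\,\mathbb E\,S(0)\theta(z^k)=\varepsilon r_*\frac{\partial y^k}{\partial\omega^*}\,\mathbb E[S(0)v]\;\mathbb E\theta'(g)+O(\varepsilon^2).$$

As $\varepsilon\to0$, the last three factors tend to $K_{k0}$, $\sqrt{1-T}$ and $1$. This proves (6).

**7. Parts (a) and (b).** Equations (3) give $K(\tau,0)=1-f(1)\tau^2/2+o(\tau^2)$.

The field $V$ is the spherical gradient of

$$\Phi(n)=\frac1{\varepsilon\beta r_*^2}\Big[\frac1N\sum_i\ln\cosh(\beta r_*\xi_i\cdot n)-\mathbb E\ln\cosh(\beta r_*\xi_1\cdot n)\Big].$$

By Lemma 2, the oscillation of $\Phi$ is at most a constant $B_1(T)$. Hence $\int_0^\infty|\bar n'|^2ds\le B_1$. For disjoint intervals $[s_j,s_j+\tau]$, Cauchy–Schwarz and (24) then give

$$2\sum_j\big(1-K(s_j+\tau,s_j)\big)\le B_1\tau .$$

This proves (a).

For $T\ge\frac12$, the relation $\mathbb E\tanh^2(\beta r_*g)=1-T$ implies $r_*^2\asymp1-T$ and $f(1)=1+O(1-T)$. Hence $f(c)/f(1)=c+O(1-T)$ on $[0,1]$.

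Lemma 2(b) with $r=r_*$ gives $V(n)=P_nAn+O(r_*+\varepsilon L)$. So a positive multiple $w$ of $\bar n$ satisfies

$$w'=Aw+O\big((r_*+\varepsilon L)|w|\big),\qquad w(0)=n^0 .$$

By (9), $n^0\cdot e^{sA}n^0=\phi(s)(1+O(\varepsilon))$. As long as $|w|\le2\sqrt{\phi(2s)}$, variation of constants and (8) give

$$|w(s)-e^{sA}n^0|\lesssim(r_*+\varepsilon L)(1+s)\sqrt{\phi(2s)} .$$

This closes the estimate when $r_*(1+s)$ is below a small absolute constant, and (24) yields (b). For larger $s$, (b) is trivial. ∎

## III. Conclusions

At small load, the ageing seen numerically in [15] can be proved and computed. For $T=1+x\sqrt\alpha$ with $x<1$, it takes the form (2) over the whole range $\alpha^{-1/2}\ll t\ll1/(\alpha\ln\alpha^{-1})$. It sets in exactly at $T_g$ and continues into the retrieval phase, where a randomly started network finds no pattern on these time scales.

In this regime the scaling variable is $t/t_w$ and the magnetization exponent is $3/4$. Both differ from the SK-like behaviour reported at larger loads. At fixed $T<1$ the slow dynamics is that of a spherical model with multi-spin interactions, even though the Hebbian couplings act only between pairs.

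The theorems do not cover the loads $\alpha\ge0.2$ of [15], nor the limit $t\to\infty$ at fixed $\alpha$. For fixed $T<1$, we have also not decided whether $K(s,s')\to0$ as $s\to\infty$. Theorem 2 reduces that question, at small load, to the explicit system (3). Numerical studies of other mixed spherical models suggest that some memory of the initial state can survive [22].
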